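\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=black]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\Ai}{\operatorname{Ai}}
\newcommand{\Bi}{\operatorname{Bi}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{defn}{Definition}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Correlation functions and edge universality for Riesz gases]{Correlation functions and edge universality\\ for higher dimensional Riesz gases}
\author{Claude}
\date{Autonomous unpublished manuscript}

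\begin{abstract}
We consider the Riesz gas in dimension $d\ge2$ with kernel $|x-y|^{-s}$, $d-2<s<d$, at any fixed temperature, in an external field whose equilibrium measure has a regular edge. No symmetry is assumed. We prove that every correlation function agrees on the whole space, up to a bounded factor, with a product of thermal equilibrium densities and pair Boltzmann factors, and that this bounded factor tends to one at the boundary of the droplet. This determines the edge statistics. The density has a universal boundary layer, which solves a fractional Poisson--Boltzmann equation on the line and is given by Airy functions when $s=d-1$ and the edge is generic. The outermost particles converge to a Poisson process. When the field is radial and the droplet is a ball, the largest modulus and the rightmost particle have Gumbel fluctuations with explicit centring and scaling. The proof rests on a maximum principle for exponential moments of the random electric potential.
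\end{abstract}

\maketitle

\section{Introduction}

How does the density of a confined repulsive gas fall to zero at the boundary, and where is its outermost particle? For the one-dimensional log gas, the answers are the Airy processes and the Tracy--Widom laws \cite{TW94,RRV11}, and they do not depend on the external field \cite{BEY14}. For determinantal planar Coulomb gases in radial fields, the largest modulus follows the Gumbel law \cite{Ri03,CP14}. The one-dimensional jellium has an explicit law of its own \cite{DKMSS17}. For other power-law interactions on the line, the rightmost particle has been studied numerically and in a harmonic approximation, with a temperature scaling different from ours \cite{KKKMMS22}.

Riesz gases in higher dimensions have neither a matrix model nor a convex Hamiltonian. Their macroscopic theory is well developed \cite{Lew22,Se24}. In particular, Byun, Forrester, Majumdar and Schehr \cite{BFMS26} computed the equilibrium measures for two families of radial fields, together with their vanishing rates at the edge. Their conjecture on a half-space constraint has since been proved in \cite{FIT26}; see also \cite{BLY26}.

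Much less is known on smaller scales. There is a large deviation principle for the spatially averaged point process \cite{LS17}, and Peilen and Serfaty \cite{PS25} proved local laws at a fixed distance from the boundary. Lambert \cite{La21} obtained Poisson statistics at the edge when the temperature is so high that each particle has an interaction energy of order one. In the Coulomb case, upper bounds on the density outside the droplet are due to Ameur \cite{Am21} and Thoma \cite{Th25}, and planar correlation functions at intermediate temperatures are treated in \cite{PPT25}. For $d\ge2$ and $d-2<s<d$ at fixed temperature, we know of no earlier result giving the edge profile or the law of an extreme particle.

We use the normalisation of \cite{BFMS26}. Fix $d\ge2$, $s\in(d-2,d)$ and $\beta>0$, and put
\begin{equation}
g(x)=\frac{1}{s|x|^{s}},\qquad \sigma=\frac{d-s}{2}\in(0,1),\qquad \eps=\beta N^{-s/d},\qquad \theta=N\eps=\beta N^{2\sigma/d}.
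\end{equation}
The Riesz gas in the external field $V$ is the probability measure
\begin{equation}\label{Gibbs}
d\PP=\frac1{Z_{N,\beta}}\exp\Big(-\eps\sum_{i<j}g(x_i-x_j)-\frac\theta2\sum_{i=1}^NV(x_i)\Big)\,dx_1\cdots dx_N
\end{equation}
on $(\R^d)^N$. Its $k$-point correlation function $\rho_k$ is $N!/(N-k)!$ times the density of $(x_1,\dots,x_k)$. The kernel satisfies
\begin{equation}
(-\Delta)^\sigma g=\mathsf c\,\delta_0,\qquad \mathsf c=\frac{2^{2\sigma-1}\pi^{d/2}\,\Gamma(\sigma)}{\Gamma(1+s/2)}.
\end{equation}
The equilibrium measure $\mu_V$ minimises $I_V[\mu]=\iint g(x-y)\,d\mu(x)\,d\mu(y)+\int V\,d\mu$ among probability measures. Its support $\Sigma$ is the droplet. For a suitable constant $c_V$, the effective potential
\[
\zeta=g*\mu_V+\tfrac12V-c_V
\]
is nonnegative and vanishes on $\Sigma$. The thermal equilibrium measure $\mu_\theta$ minimises $I_V[\mu]+\frac2\theta\int\mu\log\mu$. We identify measures with their densities. If $V$ is continuous and bounded below, and $e^{-\theta V/2}$ is integrable, then $\mu_\theta$ is unique, continuous and positive, and it solves
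\begin{equation}\label{thermal}
\log\mu_\theta+\theta\big(g*\mu_\theta+\tfrac12V\big)=\text{constant};
\end{equation}
see \cite[Section~1.2]{La21}. This is the Poisson--Boltzmann, or mean-field, approximation. At fixed $\beta$, neighbouring particles in the bulk interact with an energy of order one, so one does not expect it to describe the correlations there. The question of this paper is the following.
\smallskip
\begin{center}
\textit{How far is the gas from its mean-field approximation, and what are its statistics at the edge?}
\end{center}
\smallskip
Our answers are as follows.
\begin{itemize}
\item Theorem~\ref{Thm_corr} determines $\rho_k$ up to a bounded factor everywhere in $\R^d$, and up to a factor $1+o(1)$ near $\partial\Sigma$. It holds for every $\beta$.
\item Theorem~\ref{Thm_layer} identifies the universal density profile at the edge, with exact asymptotics on both sides.
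\item Theorem~\ref{Thm_Poisson} shows that the outermost particles form a Poisson process with explicit intensity.
\item Corollary~\ref{Cor_Gumbel} gives Gumbel laws in the rotationally symmetric case. It applies to both soft-edge families of \cite{BFMS26}, including the multicritical potentials; see Table~\ref{Table}.
\end{itemize}

The reason behind these results is that $\mu_V$ vanishes on $\partial\Sigma$, so the local coupling $\beta\mu_V^{s/d}$ is weak there. The difficulty is the long range of the interaction. The strongly coupled bulk contributes a term of order $\theta$ to the energy of a particle at the edge, and this term must be known up to $o(1)$, with no information on the phase of the bulk. We achieve this by applying a maximum principle to exponential moments of the random potential. The idea of a maximum principle for the Gibbs measure comes from Thoma's work on the Coulomb gas \cite{Th24,Th25}, where it gives upper bounds on correlation functions. We combine it with an exchange of two particles, a canonical form of the Georgii--Nguyen--Zessin identity \cite{NZ79}, and so obtain lower bounds and sharp constants. Our study of $\mu_\theta$ by comparison with barriers is a nonlocal counterpart of that of Armstrong and Serfaty \cite{AS22}.

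\section{Main results}

\subsection{Correlation functions}

Let $\tau(x)$ be the signed distance from $x$ to $\partial\Sigma$, positive outside $\Sigma$. Let $\bar x\in\partial\Sigma$ be a nearest boundary point, and let $\mathbf n_\xi$ be the outer unit normal at $\xi\in\partial\Sigma$.

\begin{defn}
Let $n$ be an odd positive integer, and set
\[
\alpha=n-\sigma,\qquad\lambda=n+\sigma .
\]
We call $V$ \emph{regular of order $n$} if the following hold.
\begin{itemize}
\item[(A1)] $V\in C^{n+1}(\R^d)$ and $\liminf_{|x|\to\infty}V(x)/\log|x|>0$.
\item[(A2)] $\Sigma$ is the closure of a bounded open set with $C^2$ boundary, and $\zeta>0$ outside $\Sigma$.
\item[(A3)] $\mu_V=m\,|\tau|^\alpha$ on $\Sigma$, where $m$ is H\"older continuous and strictly positive on $\Sigma$.
\end{itemize}
\end{defn}

The case $n=1$ is the generic behaviour in the fractional obstacle problem; compare the assumptions of \cite{PS25}. Larger $n$ correspond to multicritical edges. The droplet need not be connected. From now on $V$ is regular of order $n$, and we write
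\begin{equation}\label{constants}
\delta=\theta^{-1/\lambda},\qquad \mathsf k=\frac{\Gamma(1+\alpha)}{\Gamma(1+\lambda)},\qquad \mathsf a=e^{\alpha\pi\cot(\pi\sigma)},\qquad \kappa(\xi)=\mathsf k\,\mathsf c\,m(\xi).
\end{equation}
Lemma~\ref{Lem_zeta} shows that $\zeta(x)\sim\kappa(\bar x)\tau(x)^\lambda$ just outside $\Sigma$. Thus $\delta$ is the distance at which the confinement becomes comparable to the temperature.

\begin{thm}[\textbf{Correlation functions}]\label{Thm_corr}
There is $c>0$ such that for every $k\ge1$, all large $N$ and all distinct $z_1,\dots,z_k\in\R^d$,
\begin{equation}\label{corr}
\rho_k(z_1,\dots,z_k)=e^{\mathcal E}\prod_{j=1}^kN\mu_\theta(z_j)\prod_{i<j}e^{-\eps g(z_i-z_j)},\qquad
|\mathcal E|\le C_k\sum_{j=1}^k\min\{1,|\tau(z_j)|+\delta\}^{c}.
\end{equation}
Here $C_k$ depends only on $k,d,s,\beta$ and $V$. Moreover, uniformly on $\R^d$,
\begin{equation}\label{mu bounds}
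\mu_\theta\asymp\min\{1,|\tau|+\delta\}^{\alpha}\,e^{-\theta\zeta}.
\end{equation}
\end{thm}

The following consequence gives, for instance, the probability of an outlier up to a constant factor at every distance from the droplet.

\begin{cor}\label{Cor_hit}
For large $N$, uniformly over Borel sets $A\subset\R^d$,
\[
\PP[\,x_i\in A\text{ for some }i\,]\asymp\min\{1,N\mu_\theta(A)\}.
\]
\end{cor}

\begin{proof}
Let $\mathcal N$ be the number of particles in $A$. By Theorem~\ref{Thm_corr}, $\E\mathcal N\asymp N\mu_\theta(A)$ and $\E[\mathcal N(\mathcal N-1)]\le C(N\mu_\theta(A))^2$. Now use $(\E\mathcal N)^2/\E\mathcal N^2\le\PP[\mathcal N\ge1]\le\E\mathcal N$.
\end{proof}

\subsection{The boundary layer}

Write $t_\pm=\max\{\pm t,0\}$. The edge profile is described by the problem
\begin{equation}\label{profile}
(-\partial_t^2)^\sigma v_*=F-t_-^{\alpha},\qquad F=\exp\big(-\mathsf k\,t_+^\lambda-v_*\big),\qquad v_*+\alpha\log(1+|t|)\in L^\infty(\R),
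\end{equation}
which involves only $\sigma$ and $n$.

\begin{thm}[\textbf{Universal edge profile}]\label{Thm_layer}
Problem \eqref{profile} has exactly one continuous solution, and the following hold as $N\to\infty$.
\begin{itemize}
\item[\textup{(i)}] Let $\delta_\xi=(\theta\,\mathsf c\,m(\xi))^{-1/\lambda}$. Uniformly for $\xi\in\partial\Sigma$ and $t$ in compact sets,
\[
\frac{\rho_1(\xi+t\,\delta_\xi\mathbf n_\xi)}{N\,m(\xi)\,\delta_\xi^\alpha}\longrightarrow F(t).
\]
\item[\textup{(ii)}] If $x=x_N$ satisfies $\tau(x)\to0$ and $|\tau(x)|/\delta\to\infty$, then
\begin{equation}\label{outer}
\rho_1(x)\sim N\,m(\bar x)\,|\tau(x)|^\alpha\times
\begin{cases}1&\text{if }x\in\Sigma,\\ \mathsf a\,e^{-\theta\zeta(x)}&\text{if }x\notin\Sigma.\end{cases}
\end{equation}
Accordingly, $F(t)\sim|t|^\alpha$ as $t\to-\infty$, and $F(t)\sim\mathsf a\,t^\alpha e^{-\mathsf kt^\lambda}$ as $t\to+\infty$.
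\item[\textup{(iii)}] If $s=d-1$ and $n=1$, then
\begin{equation}\label{Airy}
F(t)=\frac{2^{1/3}}{\pi}\,\frac1{\Ai(2^{-2/3}t)^2+\Bi(2^{-2/3}t)^2}.
\end{equation}
\end{itemize}
\end{thm}

\begin{rem}[The case $s=d-1$]
This case describes Coulomb charges in $\R^{d+1}$ restricted to a hyperplane, such as a planar layer of electrons. The function \eqref{Airy} is familiar from another setting. Up to scaling, it is the integrated density of states of the Schr\"odinger operator with white noise potential \cite{Ha65}, and it appears at the edge of $\beta$-ensembles as $\beta\to0$ \cite{AD14}.
\end{rem}

\begin{rem}[Width of the layer]
For $n=1$ we have $\delta\asymp N^{-2(d-s)/(d(2+d-s))}$, which is much larger than the bulk spacing $N^{-1/d}$. The two scales merge at the Coulomb value $s=d-2$. There the density jumps at the boundary, the edge is strongly coupled, and our results do not apply.
\end{rem}

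\subsection{The outermost particles}

\begin{thm}[\textbf{Poisson statistics at the edge}]\label{Thm_Poisson}
Let $\gamma=(1+\alpha)/\lambda$ and
\[
b_N=\log(N\theta^{-\gamma})+(\gamma-1)\log\log(N\theta^{-\gamma}).
\]
The points $(\bar x_i,\ \theta\zeta(x_i)-b_N)$, where $x_i\notin\Sigma$, converge in distribution to the Poisson process on $\partial\Sigma\times(-\infty,+\infty]$ with intensity
\begin{equation}\label{intensity}
\frac{\mathsf a}{\lambda}\,m(\xi)\,\kappa(\xi)^{-\gamma}\,dS(\xi)\;e^{-y}\,dy,
\end{equation}
where $dS$ is surface measure.
\end{thm}

The quantity $N\theta^{-\gamma}$ is a positive power of $N$; see \eqref{positive power}. Note that the free energy of the bulk enters neither $b_N$ nor \eqref{intensity}.

\subsection{Rotationally symmetric gases}

Suppose that $V$ is radial and $\Sigma$ is the closed unit ball. Then $m$ and $\kappa$ are constant on $\partial\Sigma$.

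\begin{cor}[\textbf{Gumbel laws}]\label{Cor_Gumbel}
Let $(M_N,j,\Omega)$ be either
\[
\Big(\max_i|x_i|,\ 1,\ \frac{2\pi^{d/2}}{\Gamma(d/2)}\Big)\qquad\text{or}\qquad\Big(\max_i\,x_i\cdot e_1,\ \frac{d+1}2,\ (2\pi)^{\frac{d-1}2}\Big).
\]
Put $\gamma_j=(\alpha+j)/\lambda$, and
\[
\Lambda_N=\mathsf a\,m\,\Omega\,\lambda^{-j}N(\theta\kappa)^{-\gamma_j},\qquad B_N=\log\Lambda_N+(\gamma_j-j)\log\log\Lambda_N .
\]
Then, for every $y\in\R$,
\[
\lim_{N\to\infty}\PP\Big[M_N\le1+\Big(\frac{B_N+y}{\theta\kappa}\Big)^{1/\lambda}\Big]=e^{-e^{-y}}.
\]
\end{cor}

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{2.3}
\begin{tabular}{|l|c|c|c|}
\hline
Potential & Order & $m$ on $\partial\Sigma$ & $\kappa$\\
\hline
Multiple of $|x|^{2p}$, \cite[Theorem 2.6]{BFMS26} & $1$ & $\dfrac{(2p+s)\Gamma(1+\frac s2)}{2^\sigma\pi^{d/2}\Gamma(2-\sigma)}$ & $\dfrac{2^{\sigma-1}(2p+s)}{\sigma(1+\sigma)}$\\
\hline
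Degree $2n$, \cite[Theorem 2.4]{BFMS26} & $n$ & $\dfrac{2^\alpha\Gamma(n+1+\frac s2)}{\pi^{d/2}\Gamma(1+\alpha)}$ & $\dfrac{2^{\lambda-1}\Gamma(\sigma)\Gamma(n+1+\frac s2)}{\Gamma(1+\lambda)\Gamma(1+\frac s2)}$\\
\hline
\end{tabular}
\medskip
\caption{Edge data for the two explicit families, normalised so that $\Sigma$ is the unit ball.}\label{Table}
\end{table}

Both families in Table~\ref{Table} are regular. The proofs of \cite[Lemmas 3.5 and 3.6]{BFMS26} give strict inequalities for $|x|>1$, so (A2) holds. In the second family the density is a multiple of $(1-|x|^2)^\alpha$. In the first it is a positive multiple of
\[
{}_2F_1(\sigma,\sigma-p;\sigma-p+1;z)=(p-\sigma)\,z^{p-\sigma}\int_z^1u^{\sigma-p-1}(1-u)^{-\sigma}\,du,\qquad z=|x|^2 .
\]
This gives (A3) and the values in the table.

\begin{rem}[Planar electrons in a harmonic trap]
Take $d=2$, $s=1$ and $V(x)=\frac{3\pi}4|x|^2$. Then $m=3/(\sqrt2\pi)$, $\kappa=2\sqrt2$ and $\mathsf a=\gamma=1$. For every $\beta>0$, the variable
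\[
2\beta\sqrt{2N}\,\big(\max_i|x_i|-1\big)_+^{3/2}-\log(\sqrt N/\beta)
\]
therefore converges to the standard Gumbel law.
\end{rem}

\section{Estimates for the thermal equilibrium measure}\label{S3}

This section is deterministic, apart from the general Lemma~\ref{Lem_MP}~(i). Throughout the proofs $N$ is large. The letters $c,C$ denote positive constants independent of $N$, which may change from line to line.

\subsection{Maximum principles}

Let $L=\mathsf c^{-1}(-\Delta)^\sigma$. For bounded $f$ of class $C^{2\sigma+c}$ near $x$,
\begin{equation}\label{L}
Lf(x)=C_{d,s}\;\mathrm{p.v.}\!\int\frac{f(x)-f(y)}{|x-y|^{d+2\sigma}}\,dy,\qquad C_{d,s}>0.
\end{equation}
Fix a smooth radial probability density $\varphi$, supported in the unit ball and maximal at the origin. Put $\varphi_r=r^{-d}\varphi(\cdot/r)$ and $\phi_{x,R}=\varphi_R(\cdot-x)/\varphi_R(0)$, so that $|L\phi_{x,R}|\le CR^{-2\sigma}$. Let $P_r$ be the probability density proportional to $(|x|^2+r^2)^{-d/2-\sigma}$. This is the Poisson kernel of the extension problem in \cite{CS07}, and
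\begin{equation}\label{Poisson kernel}
g*P_r(x)=s^{-1}(|x|^2+r^2)^{-s/2}.
\end{equation}
Splitting the integral at a suitable radius gives
\begin{equation}\label{interp}
\|g*\nu\|_\infty\le C\|\nu\|_\infty^{s/d}\|\nu\|_1^{1-s/d}.
\end{equation}

Let $\cA$ be the class of functions $f=g*\nu+b$, where $b\in\R$ and $\nu$ is continuous, bounded and integrable. Such an $f$ is continuous, tends to $f(\infty)=b$ at infinity, and satisfies $Lf=\nu$. We call $\int\nu$ the \emph{charge} of $f$. A $C^2$ function that is constant outside a compact set belongs to $\cA$ and has charge zero, as one sees from the Fourier transform.

\begin{lem}\label{Lem_MP}
\textup{(i)} Let $u=g*\nu+b$ be a random element of $\cA$ with positive charge. Suppose that $\|\nu\|_1$, $\|\nu\|_{C^2}$ and $|b|$ have deterministic bounds, and let $q>0$. Then $G(x)=\E e^{qu(x)}$ attains its maximum at a point $x_*$, and
\[
\E\big[e^{qu(x_*)}Lu(x_*)\big]>0 .
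\]
\textup{(ii)} Let $f\in\cA$ have nonnegative charge. If $Lf<0$ on $\{f>0\}$, then $f\le0$.
\end{lem}

\begin{proof}
(i) For $x\in\R^d\cup\{\infty\}$ let $f^x(y)=\E[e^{qu(x)}u(y)]/G(x)$. This is a $C^2$ element of $\cA$ with positive charge. Jensen's inequality gives
\begin{equation}\label{tilt}
G(y)\ge G(x)\exp\big(q(f^x(y)-f^x(x))\big).
\end{equation}
By \eqref{Poisson kernel} and dominated convergence,
\[
sR^s\int\big(f^\infty-f^\infty(\infty)\big)P_R\longrightarrow\int Lf^\infty>0\qquad(R\to\infty).
\]
Hence $f^\infty(y)>f^\infty(\infty)$ for some $y$, and $G(y)>G(\infty)$ by \eqref{tilt}. So $G$ attains its maximum at some $x_*\in\R^d$. By \eqref{tilt}, the nonconstant function $f^{x_*}$ has a global maximum at $x_*$. Therefore $Lf^{x_*}(x_*)>0$ by \eqref{L}, which is the claim.

(ii) Suppose that $S=\sup f>0$. Apply (i) to the deterministic function $f*\varphi_r+r\,g*\varphi$. At a maximum point $x_r$ we get $(Lf)*\varphi_r(x_r)+r\varphi(x_r)>0$. For small $r$ we have $f>S/2$ on $B(x_r,r)$. The first term is then negative, so $|x_r|\le1$. A limit point $x$ of $x_r$ as $r\to0$ satisfies $f(x)>0$ and $Lf(x)\ge0$, a contradiction.
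\end{proof}

We also use the standard interior estimate \cite[Corollary 2.5]{RS14}. If $f$ is bounded and $Lf$ is bounded on $B(x,R)$, then
\begin{equation}\label{Holder}
|f(y)-f(y')|\le C\Big(\frac{|y-y'|}R\Big)^{\sigma}\Big(\|f\|_{\infty}+R^{2\sigma}\|Lf\|_{L^\infty(B(x,R))}\Big),\qquad y,y'\in B(x,R/4).
\end{equation}

\subsection{Barriers}

Fix $t_0\le1/4$ so small that $\tau$ is $C^2$ and $\bar x$ is unique on $\{|\tau|<3t_0\}$. Let $\tilde\tau=\vartheta(\tau)$, where $\vartheta$ is smooth, odd and nondecreasing, $\vartheta(t)=t$ on $[0,t_0]$, and $\vartheta=2t_0$ on $[2t_0,\infty)$. Let $J:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,-2]$ and to $1$ on $[-1,\infty)$. For $0<\ell\le t_0/8$ define
\[
D_\ell=(\tilde\tau^2+\ell^2)^{1/2},\qquad J_\ell=J(\tilde\tau/\ell),\qquad\omega_\ell(x)=D_\ell(x)^{-2\sigma}(1+|x|)^{-d-2\sigma}.
\]
Then $\ell\le D_\ell\le1$ and $D_\ell\asymp\min\{1,|\tau|+\ell\}$. Also $|\nabla D_\ell|\le C$ and $|\nabla^2D_\ell|\le C/D_\ell$. Since $\partial\Sigma$ is compact and $C^2$,
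\begin{equation}\label{volume}
|\{D_\ell<t\}\cap B(x,R)|\le CtR^{d-1}\qquad(t\le t_0,\ R>0).
\end{equation}

\begin{lem}\label{Lem_barrier}
The following hold with constants independent of $\ell$.
\begin{itemize}
\item[\textup{(i)}] $|L\log D_\ell|+|LJ_\ell|\le C\omega_\ell$ on $\R^d$, and $LJ_\ell\ge c\,\omega_\ell$ on $\{\tau\ge-\ell\}$.
\item[\textup{(ii)}] For all sufficiently small $a>0$, the function $W_\ell=D_\ell^a(1+J_\ell)$ satisfies $|LW_\ell|\le CD_\ell^a\omega_\ell$ on $\R^d$, and $LW_\ell\ge0$ on $\{\tau\ge-\ell\}$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\varrho=D_\ell(x)$ and $0<a\le\sigma$. Suppose first that $x$ lies in a fixed large ball. On $B(x,c\varrho)$ we have $D_\ell\asymp\varrho$. The Hessians of $\log D_\ell$, $J_\ell$, $D_\ell^a$ and $D_\ell^aJ_\ell$ are bounded there by $C\varrho^{-2}$ times $1$, $1$, $a\varrho^a$ and $\varrho^a$, respectively.

For $R\ge c\varrho$ we have $D_\ell\le CR$ on $B(x,R)$. By \eqref{volume}, the average of $|\log(D_\ell/\varrho)|$ over this ball is at most $C\log(2+R/\varrho)$. On the same ball,
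\[
|D_\ell^a-\varrho^a|\le Ca\varrho^a(R/\varrho)^\sigma|\log(D_\ell/\varrho)|.
\]
Summing over dyadic values of $R$ in \eqref{L}, we obtain
\begin{equation}\label{Lbounds}
|L\log D_\ell|+|LJ_\ell|\le C\omega_\ell,\qquad|L(D_\ell^a)|\le CaD_\ell^a\omega_\ell,\qquad|L(D_\ell^aJ_\ell)|\le CD_\ell^a\omega_\ell,
\end{equation}
with $C$ independent of $a$. These bounds also hold for large $|x|$. Indeed, each of the four functions differs from a constant by a function with fixed compact support and $L^1$ norm at most $C$, or at most $Ca$ in the case of $D_\ell^a$.

Now let $\tau(x)\ge-\ell$, so that $J_\ell(x)=1$. The set $\{\tau\le-2\ell\}$ contains a ball of radius comparable to $\varrho$ on which $D_\ell\asymp\varrho$. If $\tau(x)\le t_0$, it can be taken on the normal through $\bar x$, at distance $O(\varrho)$ from $x$. Otherwise we take a fixed ball. Hence, for $0\le a\le\sigma$,
\[
-L\big(D_\ell^a(1-J_\ell)\big)(x)=C_{d,s}\int\frac{D_\ell^a(1-J_\ell)(y)}{|x-y|^{d+2\sigma}}\,dy\ge c\varrho^a\omega_\ell(x).
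\]
The case $a=0$ completes (i). For (ii), write $W_\ell=2D_\ell^a-D_\ell^a(1-J_\ell)$ and use \eqref{Lbounds} with $a$ small.
\end{proof}

\subsection{Behaviour of $\zeta$ and $\mu_\theta$ near the boundary}

\begin{lem}\label{Lem_zeta}
For $0<\tau(x)\le t_0$ we have $\zeta(x)=\kappa(\bar x)\tau(x)^\lambda(1+O(\tau(x)^c))$. Moreover, $\zeta\asymp\tau^\lambda$ on this set, and $\zeta(x)\ge c\log(2+|x|)$ when $\tau(x)\ge t_0$.
\end{lem}

\begin{proof}
Choose coordinates in which $\bar x=0$ and the outer normal is $e_1$. Let
\[
\mathcal R(t,y)=g(te_1-y)-\sum_{j=0}^n\frac{t^j}{j!}(\partial_1^jg)(-y).
\]
Each term is integrable against $\mu_V$, because $\mu_V(y)\le C|y|^\alpha$ and $\alpha-s-n>-d$. By (A1),
\[
\zeta(te_1)=\mathcal P(t)+\int\mathcal R(t,y)\mu_V(y)\,dy+O(|t|^{n+1})
\]
for a polynomial $\mathcal P$ of degree at most $n$. By (A2) and (A3), $|\mu_V(y)-m(0)(y_1)_-^\alpha|\le C|y|^{\alpha+c}$ for some $c\in(0,1-\sigma)$. The function $\mathcal R$ is homogeneous of degree $-s$, and $\mathcal R(\pm1,y)=O(|y|^{-s-n-1})$ at infinity. Therefore
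\[
\zeta(te_1)=\mathcal P(t)+m(0)\,\Xi(t)+O(|t|^{\lambda+c}),\qquad\Xi(t)=\int\mathcal R(t,y)(y_1)_-^\alpha\,dy=\Xi(\operatorname{sgn}t)\,|t|^\lambda .
\]
Since $\zeta(te_1)=0$ for small $t<0$, the polynomial $\mathcal P$ vanishes.

It remains to compute $\Xi(1)$. For $t>0$, the beta integral and the duplication formula give
\[
\int_{\R^{d-1}}\partial_1g(t,y')\,dy'=-\mathsf c\,\frac{\Gamma(2-2\sigma)}{\Gamma(\sigma)\Gamma(1-\sigma)}\,t^{2\sigma-2}.
\]
As $n$ is odd, it follows that
\[
\Xi^{(n+1)}(t)=\mathsf c\,\frac{\Gamma(n+2-2\sigma)}{\Gamma(\sigma)\Gamma(1-\sigma)}\int_0^\infty(t+u)^{2\sigma-2-n}u^\alpha\,du=\mathsf c\,\frac{\Gamma(1+\alpha)}{\Gamma(\sigma)}\,t^{\sigma-1}.
\]
Thus $\Xi(1)=\mathsf k\,\mathsf c$. All errors are uniform in $\bar x$. The remaining bounds follow from (A1) and (A2).
\end{proof}

Write $\mu_\theta=e^{-\theta\zeta-v}$. By \eqref{thermal}, the function $v$ belongs to $\cA$, has charge zero, and satisfies
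\begin{equation}\label{v eq}
Lv=\theta\big(e^{-\theta\zeta-v}-\mu_V\big).
\end{equation}

\begin{prop}\label{Prop_thermal}
We have $|v+\alpha\log D_\delta|\le C$ on $\R^d$; that is, \eqref{mu bounds} holds. Moreover,
\begin{equation}\label{interior}
|v(x)+\log\mu_V(x)|\le C(\delta/|\tau(x)|)^c\qquad\text{if }\tau(x)\le-\delta .
\end{equation}
\end{prop}

\begin{proof}
Let $\ell=A\delta$ with $A\ge1$ fixed. Lemma~\ref{Lem_zeta} and the identity $\theta\delta^\lambda=1$ give
\begin{equation}\label{weights}
\theta D_\ell^\alpha\ge A^\lambda\omega_\ell\quad\text{on }\R^d,\qquad\theta D_\ell^\alpha e^{-\theta\zeta}\le C_A\,\omega_\ell\quad\text{on }\{\tau\ge-\ell\}.
\end{equation}

\emph{Upper bound.} Let $\overline v=-\alpha\log D_\ell+K_1J_\ell+K_2$. By Lemma~\ref{Lem_barrier} we can fix $K_1$ and $C_1$, independently of $A$, so that $L\overline v\ge\omega_\ell$ on $\{\tau\ge-\ell\}$ and $|L\overline v|\le C_1\omega_\ell$ everywhere. On $\{\tau<-\ell\}$ we have $\mu_V\asymp D_\ell^\alpha$, so we can fix $A$ with $\theta\mu_V\ge2C_1\omega_\ell$ there.

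On $\{v>\overline v\}$ we have $\mu_\theta\le e^{-K_2}D_\ell^\alpha e^{-\theta\zeta}$. For large $K_2$, this gives $\theta\mu_\theta<\omega_\ell$ if $\tau\ge-\ell$, and $\mu_\theta<\mu_V/2$ if $\tau<-\ell$. In both cases $Lv<L\overline v$. By Lemma~\ref{Lem_MP}~(ii), $v\le\overline v$.

\emph{Lower bound.} Let $\underline v=-\alpha\log D_\delta-K_1J_\delta-K_2$. Outside $\Sigma$ we have $Lv>0>L\underline v$. On $\Sigma\cap\{v<\underline v\}$, for large $K_2$,
\[
Lv\ge\theta(e^{K_2}D_\delta^\alpha-\mu_V)>C_1\omega_\delta\ge L\underline v .
\]
Hence $v\ge\underline v$.

\emph{Proof of \eqref{interior}.} Put $f=v+\alpha\log D_\delta$ and $h=\mu_V/D_\delta^\alpha$. Then $f$ is bounded, and
\[
Lf=\theta D_\delta^\alpha(e^{-f}-h)+O(\omega_\delta)\quad\text{on }\Sigma .
\]
Let $\varrho=D_\delta(x)$ and $\eta=\delta/\varrho$. We may assume that $\eta$ is small. On the ball $B(x,R)\subset\Sigma$, where $R=\varrho\sqrt\eta$, we have $D_\delta\asymp\varrho$, $h\asymp1$ and $\log h=\log h(x)+O(\eta^c)$, with $c<1$. Consider
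\[
\overline f=-\log h(x)+K\eta^c+C_0(1-\phi_{x,R}),\qquad C_0=\|f\|_\infty+|\log h(x)| .
\]
The set $\{f>\overline f\}$ lies in $B(x,R)$. For large $K$, on this set
\[
Lf\le-c'K\eta^c\,\theta\varrho^\alpha+C\varrho^{-2\sigma},\qquad L\overline f\ge-CR^{-2\sigma}.
\]
Since $\theta\varrho^\alpha R^{2\sigma}=\eta^{-n}$, we get $Lf<L\overline f$ there. Thus $f\le\overline f$, and $f(x)+\log h(x)\le K\eta^c$. The opposite bound follows by reversing the signs of the last two terms of $\overline f$.
\end{proof}

Set
\[
\cK=\{\tau\le\delta\log N\},\qquad h_0=\theta\,g*(\mu_\theta\one_{\cK^c}).
\]
Since $\lambda>1$, it follows from \eqref{mu bounds}, Lemma~\ref{Lem_zeta} and \eqref{interp} that
\begin{equation}\label{tail}
\mu_\theta(\cK^c)+\|h_0\|_\infty=O(N^{-2}).
\end{equation}

\begin{lem}\label{Lem_osc}
There is $c_1>0$ such that $N^{c_1-1/d}=o(\delta)$ and the following holds. On every ball of radius $r\le N^{c_1-1/d}$ that meets $\cK$, the oscillation of $\log\mu_\theta$ is $O(N^{-c_1})$.
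\end{lem}

\begin{proof}
We have $\delta\asymp N^{b-1/d}$ with $b=\alpha/(d\lambda)$. Take $c_1\le b/2$, so that $r/\delta\le CN^{-b/2}$, and let $b'=\sigma b/(4\alpha)$. If the ball meets $\{\tau\le-\delta N^{b'}\}$, the oscillation is a negative power of $N$ by \eqref{interior} and (A3).

Otherwise the ball lies in $\{-\delta N^{b'}\le\tau\le2\delta\log N\}$. On the concentric ball of radius $\delta$ we have $|Lv|\le C\delta^{-2\sigma}N^{\alpha b'}$, while $\|v\|_\infty\le C\log N$. By \eqref{Holder}, the oscillation of $v$ is $O(N^{-\sigma b/4})$. By Lemma~\ref{Lem_zeta}, that of $\theta\zeta$ is at most $C(\log N)^\lambda(r/\delta+(\delta\log N)^c)$. Decreasing $c_1$ finishes the proof.
\end{proof}

\section{Proof of Theorem~\ref{Thm_corr}}\label{S4}

For a configuration $Y$ of at most $N$ points, define the normalised fluctuation potential
\[
w_Y=\eps\sum_{y\in Y}g(\cdot-y)-\theta\,g*\mu_\theta+b_Y,
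\]
where the constant $b_Y$ makes $p_Y=e^{-w_Y}\mu_\theta$ a probability density. For fixed $N$, the constants $b_Y$ are bounded: use $g\ge0$ on one side and Jensen's inequality on the other. Write $X=\{x_1,\dots,x_N\}$ and $Y_k=\{x_{k+1},\dots,x_N\}$. By \eqref{Gibbs} and \eqref{thermal}, $p_{Y_1}$ is the conditional density of $x_1$ given $Y_1$.

The proof has four steps.
\begin{itemize}
\item In Lemmas~\ref{Lem_submean} and \ref{Lem_det} we collect bounds valid for every configuration.
\item In Proposition~\ref{Prop_neg} we bound all moments of $e^{-w_{Y_k}}$, with a constant tending to one at the edge.
\item In Proposition~\ref{Prop_pos} we bound a positive exponential moment of the smoothed potential.
\item In Proposition~\ref{Prop_mean} we combine these with a barrier, and show that the upper bound on $\E w_{Y_1}$ tends to zero at the edge.
\end{itemize}
The theorem then follows from the inequalities of H\"older and Jensen.

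\subsection{Deterministic bounds}

Put $\Delta_Y=\eps\|g*p_Y\|_\infty$. We have $b_Y-b_{Y\cup\{y\}}=-\log\int e^{-\eps g(\cdot-y)}p_Y$, which lies in $[0,\Delta_Y]$ by Jensen's inequality. Hence
\begin{equation}\label{add}
w_Y-\Delta_Y\le w_{Y\cup\{y\}}\le w_Y+\eps g(\cdot-y).
\end{equation}

Let $r_0=N^{-1/d}$. We use the scales $r=Tr_0$ with $1\le T\le N^{c_1}$, for which
\[
\theta r^{2\sigma}=\beta T^{2\sigma},\qquad\eps\,g*\varphi_r\le CT^{-s}.
\]
Let $\chi_r(x)=|x|^{-s}\min\{1,r^2/|x|^2\}$.

\begin{lem}\label{Lem_submean}
There is $C_0\ge1$ such that, with $\psi_r=\varphi_r*P_{C_0r}$, every $Y$ satisfies
\begin{equation}\label{submean}
w_Y\ge w_Y*\psi_r-CT^{2\sigma}D_\delta^{1-\sigma}.
\end{equation}
Moreover, $|g-g*\varphi_r|\le C\chi_r$ and $\theta\,\chi_r*\mu_\theta\le CT^{2\sigma}D_\delta^{1-\sigma}$.
\end{lem}

\begin{proof}
The bound on $g-g*\varphi_r$ follows from Taylor's formula. For $R\ge r$, \eqref{Poisson kernel} gives
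\[
g-g*P_R\ge\tfrac12R^2(|x|^2+R^2)^{-s/2-1},\qquad|g*P_R*\varphi_r-g*P_R|\le Cr^2(|x|^2+R^2)^{-s/2-1}.
\]
Taking $R=C_0r$ with $C_0$ large, we obtain $0\le g-g*\psi_r\le C\chi_r$. Therefore $w_Y-w_Y*\psi_r\ge-C\theta\,\chi_r*\mu_\theta$.

Since $\alpha\ge1-\sigma$, \eqref{mu bounds} gives $\mu_\theta(x+z)\le C(D_\delta(x)^{1-\sigma}+|z|^{1-\sigma})$. As $\sigma<1$, we have $\int\chi_r=Cr^{2\sigma}$ and $\int\chi_r|z|^{1-\sigma}\,dz=Cr^{1+\sigma}$. The last claim follows because $r\le\delta\le D_\delta$.
\end{proof}

\begin{lem}\label{Lem_det}
Every $Y$ satisfies $\|p_Y\|_\infty\le CN$ and $\Delta_Y\le C$.
\end{lem}

\begin{proof}
Let $U=\eps\sum_{y\in Y}g(\cdot-y)$ and $\Phi=U+\theta V/2$. Then $p_Y=e^{-\Phi}/Z$ with $Z=\int e^{-\Phi}$. Since $U*\varphi\le C\theta$, Jensen's inequality gives $Z\ge ce^{-C\theta}$. By (A1), $p_Y\le C$ outside a fixed compact set.

Let $x$ lie in this set. Consider the symmetric probability density
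\[
\tilde P=P_{r_0}\one_{B(0,1)}+\eta\,\varphi,\qquad\eta=\int_{|y|>1}P_{r_0}\le Cr_0^{2\sigma}.
\]
By \eqref{Poisson kernel}, $U*\tilde P\le U+C\theta r_0^{2\sigma}$. By Taylor's formula,
\[
V*\tilde P(x)\le V(x)+C\int|y|^2\tilde P(y)\,dy\le V(x)+Cr_0^{2\sigma}.
\]
Hence $\Phi*\tilde P(x)\le\Phi(x)+C$. Jensen's inequality now gives
\[
e^{-\Phi(x)}\le C\,(e^{-\Phi}*\tilde P)(x)\le C\|\tilde P\|_\infty Z\le CNZ .
\]
The bound on $\Delta_Y$ follows from \eqref{interp}.
\end{proof}

\subsection{Exponential moments of the potential}

\begin{prop}\label{Prop_neg}
There is $c_2>0$ such that, for all fixed $k\ge1$ and $q\ge1$,
\begin{equation}\label{neg}
\E\,e^{-qw_{Y_k}(x)}\le1+C_{k,q}D_\delta(x)^{c_2}\quad(x\in\R^d),\qquad\E\,\Delta_{Y_k}^q\le C_{k,q}\,\eps^q .
\end{equation}
\end{prop}

\begin{proof}
Fix $r=Tr_0$, and let $U_Y=(w_Y+h_0)*\varphi_r$ and $G(x)=\E e^{-qU_{Y_1}(x)}$. Constants may depend on $k$ and $q$, but not on $T$.

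\emph{Step 1: the maximum point.} We have
\[
-LU_{Y_1}=\theta(\mu_\theta\one_{\cK})*\varphi_r-\eps\sum_{j=2}^N\varphi_r(\cdot-x_j).
\]
The charge of $-U_{Y_1}$ is $\eps(1-N\mu_\theta(\cK^c))$, which is positive by \eqref{tail}. By Lemma~\ref{Lem_MP}~(i) and exchangeability, $G$ attains its maximum $G_*$ at a point $x_*$ where
\begin{equation}\label{at max}
(N-1)\,\E\big[e^{-qU_{Y_1}(x_*)}\varphi_r(x_*-x_2)\big]<N\,G_*\,(\mu_\theta\one_\cK)*\varphi_r(x_*).
\end{equation}
In particular, the ball $B=B(x_*,r)$ meets $\cK$.

\emph{Step 2: exchanging two particles.} Let $Y'=Y_2\cup\{x_1\}$. Exchanging $x_1$ and $x_2$ turns the expectation in \eqref{at max} into $\E[e^{-qU_{Y'}(x_*)}\varphi_r(x_*-x_1)]$. By \eqref{add},
\[
U_{Y'}\le U_{Y_2}+CT^{-s}\le U_{Y_1}+\Delta_{Y_2}+CT^{-s}.
\]
The right-hand side does not involve $x_1$. Moreover, by Jensen's inequality and $h_0\ge0$,
\[
\E[\varphi_r(x_*-x_1)\mid Y_1]=\int\varphi_r(x_*-y)\,e^{-w_{Y_1}(y)}\mu_\theta(y)\,dy\ge e^{-U_{Y_1}(x_*)}\inf_B\mu_\theta .
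\]
Inserting these bounds in \eqref{at max} and using Lemma~\ref{Lem_osc}, we obtain
\begin{equation}\label{key}
\E\big[e^{-(q+1)U_{Y_1}(x_*)-q\Delta_{Y_2}}\big]\le\big(1+CT^{-s}+CN^{-c_1}\big)\,G_* .
\end{equation}

\emph{Step 3: a bound with a large constant.} We have $\Delta_{Y_2}\le C$ and $\E e^{-(q+1)U_{Y_1}(x_*)}\ge G_*^{1+1/q}$. So \eqref{key} gives $G_*\le C$, for every fixed $q$. Next, \eqref{submean} and \eqref{add} yield
\[
w_{Y_k}\ge w_{Y_1}*\psi_r-CT^{-s}-CT^{2\sigma}D_\delta^{1-\sigma}.
\]
Since $\psi_r=\varphi_r*P_{C_0r}$, Jensen's inequality and \eqref{tail} give
\begin{equation}\label{pointwise}
\E e^{-qw_{Y_k}(x)}\le G_*\exp\big(CT^{-s}+CT^{2\sigma}D_\delta(x)^{1-\sigma}\big).
\end{equation}
Taking $T=1$ shows that $\E e^{-qw_{Y_k}(x)}\le C$ for all $x$. For $q>d/(d-s)$, H\"older's inequality gives $\Delta_Y^q\le C\eps^q\int e^{-qw_Y}\mu_\theta$. This proves the second bound in \eqref{neg} for large $q$, and hence for all $q$.

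\emph{Step 4: the sharp constant.} By Step 3 and the Cauchy--Schwarz inequality,
\[
\E\big[e^{-(q+1)U_{Y_1}(x_*)}(1-e^{-q\Delta_{Y_2}})\big]\le C\eps .
\]
So \eqref{key} improves to $G_*^{1+1/q}\le(1+CT^{-s}+CN^{-c_1})G_*+C\eps$. It follows that
\[
G_*\le1+C(T^{-s}+N^{-c_1}+\eps).
\]
Finally, given $x$, use \eqref{pointwise} with $T=D_\delta(x)^{-b}$. Here $b>0$ is so small that $2\sigma b<1-\sigma$ and $\delta^{-b}\le N^{c_1}$. Since $D_\delta\ge\delta$ and $\delta$ is a negative power of $N$, every error term is bounded by a constant times a positive power of $D_\delta(x)$.
\end{proof}

From now on we write $w=w_{Y_1}$.

\begin{prop}\label{Prop_pos}
There is $q_0\in(0,1)$ such that $\E\exp\big(q_0\,w*\varphi_{r_0}(x)\big)\le C$ for all $x\in\R^d$.
\end{prop}

\begin{proof}
We have $\psi_{r_0}\ge cr_0^{-d}$ on $B(0,2r_0)$. Hence there is $q_0\in(0,1)$ such that, whenever $|x-y|\le r_0$,
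\[
\psi_{r_0}(y-\cdot)=q_0\,\varphi_{r_0}(x-\cdot)+(1-q_0)\,\pi_{x,y}
\]
for a probability density $\pi_{x,y}$. By \eqref{submean}, Jensen's inequality and Proposition~\ref{Prop_neg},
\begin{equation}\label{Harnack}
\E\exp\big(q_0\,w*\varphi_{r_0}(x)-w(y)\big)\le C\,\E\exp\Big(-(1-q_0)\int w\,\pi_{x,y}\Big)\le C .
\end{equation}

Let $u=(w_X+\eps\,g*\mu_\theta)*\varphi_{r_0}$. It has charge $\eps>0$ and is symmetric in the particles. By \eqref{add} and Lemma~\ref{Lem_det}, $|u-w*\varphi_{r_0}|\le C$. Lemma~\ref{Lem_MP}~(i) provides a maximum point $x_*$ of $G=\E e^{q_0u}$ at which
\begin{align*}
(N-1)\,G(x_*)\,\mu_\theta*\varphi_{r_0}(x_*)&\le N\,\E\big[e^{q_0u(x_*)}\varphi_{r_0}(x_*-x_1)\big]\\
&\le CN\int\varphi_{r_0}(x_*-y)\,\mu_\theta(y)\,\E\exp\big(q_0\,w*\varphi_{r_0}(x_*)-w(y)\big)\,dy .
\end{align*}
In the second line we conditioned on $Y_1$. By \eqref{Harnack}, the last expression is at most $CN\mu_\theta*\varphi_{r_0}(x_*)$. Since $\mu_\theta>0$, we conclude that $G(x_*)\le C$.
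\end{proof}

\subsection{The mean potential and conclusion of the proof}

\begin{prop}\label{Prop_mean}
There is $c>0$ such that $\E w(x)\le CD_\delta(x)^c$ for all $x\in\R^d$.
\end{prop}

\begin{proof}
Let $\Theta=\E e^{-w}$. This function is continuous, and $\Theta\le C$ by Proposition~\ref{Prop_neg}. Each particle has density $\Theta\mu_\theta$. By Lemma~\ref{Lem_submean},
\[
\E|w-w*\varphi_{r_0}|\le C\theta\,\chi_{r_0}*\mu_\theta\le CD_\delta^{1-\sigma}.
\]
With Proposition~\ref{Prop_pos}, this gives $\E(w-M)_+\le C/M+CD_\delta^{1-\sigma}$ for $M\ge1$.

Every real $t$ satisfies $t\le2M|1-e^{-t}|+(t-M)_+$. Put $S=\E(1-e^{-w})^2$, which is bounded. Taking $t=w$ and optimising over $M\ge1$, we find
\[
\E w\le CS^{1/4}+CD_\delta^{1-\sigma}.
\]
By Proposition~\ref{Prop_neg} with $q=2$,
\[
S=1-2\Theta+\E e^{-2w}\le2(1-\Theta)+CD_\delta^{c_2}.
\]

Now let $\hat w=\E w+\eps\,g*(\Theta\mu_\theta)$. Then $0\le\hat w-\E w\le C\eps$. Also $\hat w\in\cA$ has charge zero, and
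\[
L\hat w=-\theta\mu_\theta(1-\Theta).
\]
Let $\ell=\sqrt\delta$. Fix $a\in(0,\lambda/3)$ so small that Lemma~\ref{Lem_barrier}~(ii) applies and the bounds above give
\[
\hat w\le C(1-\Theta)_+^{1/4}+CD_\ell^a .
\]
For a large constant $K$, we then have $1-\Theta\ge D_\ell^{4a}$ on the set $\{\hat w>KW_\ell\}$. On this set,
\[
L\hat w\le-\theta\mu_\theta D_\ell^{4a}<0 .
\]
If $\tau\ge-\ell$, then $LW_\ell\ge0$. If $\tau<-\ell$, then $\theta\mu_\theta D_\ell^{4a}\ge c\theta D_\ell^{\alpha+4a}$ and $|LW_\ell|\le CD_\ell^{a-2\sigma}$. The ratio of these two bounds is at least $c\theta\ell^{\lambda+3a}=c\,\delta^{(3a-\lambda)/2}$, which tends to infinity. In both cases $L(\hat w-KW_\ell)<0$.

By Lemma~\ref{Lem_MP}~(ii), $\hat w\le KW_\ell\le2KD_\ell^a\le CD_\delta^{a/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm_corr}]
The bound \eqref{mu bounds} is in Proposition~\ref{Prop_thermal}. Given $Y_k$, the particles $x_1,\dots,x_k$ have joint density
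\[
\frac1{\mathcal Z}\prod_{j=1}^kp_{Y_k}(z_j)\prod_{i<j}e^{-\eps g(z_i-z_j)}.
\]
Positivity of $g$ and Jensen's inequality give $e^{-k^2\Delta_{Y_k}}\le\mathcal Z\le1$. Thus \eqref{corr} holds with
\[
e^{\mathcal E}=\frac{N!}{N^k(N-k)!}\;\E\Big[\frac1{\mathcal Z}\prod_{j=1}^ke^{-w_{Y_k}(z_j)}\Big].
\]
The prefactor is $1+O(1/N)$. By Lemma~\ref{Lem_det} and \eqref{neg}, $\E\mathcal Z^{-k-1}\le1+C\eps$. H\"older's inequality with $k+1$ equal exponents and \eqref{neg} now give $\mathcal E\le C\sum_jD_\delta(z_j)^c$.

For the lower bound, \eqref{add} and \eqref{neg} give
\[
\E w_{Y_k}\le\E w+\sum_{i=2}^k\E\Delta_{Y_i}\le\E w+C\eps .
\]
By Jensen's inequality and Proposition~\ref{Prop_mean},
\[
\mathcal E\ge-\frac CN-\sum_j\E w_{Y_k}(z_j)\ge-C\sum_jD_\delta(z_j)^c.\qedhere
\]
\end{proof}

\section{Proofs of Theorems~\ref{Thm_layer} and \ref{Thm_Poisson}}\label{S5}

By Theorem~\ref{Thm_corr}, $\rho_1(x)\sim N\mu_\theta(x)$ whenever $\tau(x)\to0$. It therefore suffices to prove Theorem~\ref{Thm_layer} with $N\mu_\theta$ in place of $\rho_1$. We do this by two blow-up arguments, one at the scale $\delta$ and one at larger scales.

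\subsection{Proof of Theorem~\ref{Thm_layer}}

The equations below are understood in the sense of distributions. By \eqref{Holder}, their right-hand sides are locally H\"older continuous. By the interior Schauder estimate \cite[Section 2]{RS14}, the solutions are then locally $C^{2\sigma+c}$, and \eqref{L} applies pointwise.

\begin{lem}\label{Lem_Liouville}
Let $H\subset\R^d$ be a closed half-space. Let $f$ be bounded and measurable on $\R^d$, and locally $C^{2\sigma+c}$ outside $H$. If $Lf\le0$ on $\{f>0\}\setminus H$, then $\sup f\le\max\{0,\sup_Hf\}$.
\end{lem}

\begin{proof}
Suppose that $S=\sup f$ is larger. For small $\eta>0$, choose $y\notin H$ with $f(y)>S-\eta$, and let $R=\operatorname{dist}(y,H)/2$. The function $\tilde f=f+\eta\phi_{y,R}$ has a global maximum at some $y'\in B(y,R)$, and $f(y')>S-\eta>0$. Hence $L\tilde f(y')\le C\eta R^{-2\sigma}$. On the other hand, keeping only the integral over $H$ in \eqref{L} gives $L\tilde f(y')\ge c(S-\sup_Hf)R^{-2\sigma}$. This is impossible for small $\eta$.
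\end{proof}

\emph{Uniqueness.} Consider the $d$-dimensional version of \eqref{profile}, namely
\begin{equation}\label{profile d}
(-\Delta)^\sigma u=e^{-\mathsf k(y_1)_+^\lambda-u}-(y_1)_-^\alpha,\qquad u+\alpha\log(1+|y_1|)\in L^\infty(\R^d).
\end{equation}
The difference $f$ of two continuous solutions is bounded. It satisfies $Lf=-bf$ for a function $b\ge0$, with $b\ge c$ on $\{y_1\le0\}$. Suppose that $S=\sup f>0$. By Lemma~\ref{Lem_Liouville}, for every small $\eta>0$ there is $y$ with $y_1\le-1$ and $f(y)>S-\eta$. At a maximum point $y'\in B(y,1)$ of $f+\eta\phi_{y,1}$ we get
\[
c(S-\eta)\le-Lf(y')\le C\eta,
\]
a contradiction. By symmetry $f=0$.

So \eqref{profile d} has at most one solution, and by translation invariance that solution depends only on $y_1$. Problems \eqref{profile} and \eqref{profile d} are therefore equivalent.

\emph{Existence and part \textup{(i)}.} Take any sequence $\xi=\xi_N\in\partial\Sigma$, and rotate coordinates so that $\mathbf n_\xi=e_1$. Let
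\[
u_N(y)=v(\xi+\delta_\xi y)+\log\big(m(\xi)\delta_\xi^\alpha\big).
\]
Since $\theta\,\mathsf c\,m(\xi)\delta_\xi^\lambda=1$, equation \eqref{v eq} becomes
\[
(-\Delta)^\sigma u_N=e^{-\theta\zeta(\xi+\delta_\xi y)-u_N}-\frac{\mu_V(\xi+\delta_\xi y)}{m(\xi)\delta_\xi^\alpha}.
\]
By Lemma~\ref{Lem_zeta} and (A3), $\theta\zeta(\xi+\delta_\xi y)\to\mathsf k(y_1)_+^\lambda$ and the last fraction tends to $(y_1)_-^\alpha$, both locally uniformly. By Proposition~\ref{Prop_thermal}, $u_N+\alpha\log(D_\delta(\xi+\delta_\xi y)/\delta)$ is uniformly bounded. In particular, $|u_N(y)|\le C\log(2+|y|)$.

Applying \eqref{Holder} to $v+\alpha\log D_\delta$ shows that the $u_N$ are locally equicontinuous. Every limit point solves \eqref{profile d}. Hence a solution $v_*$ exists and $u_N(y)\to v_*(y_1)$ locally uniformly. This proves (i).

\emph{Part \textup{(ii)}.} For $x\in\Sigma$, the claim follows from \eqref{interior}. Let $x\notin\Sigma$, and put $\xi=\bar x$ and $t=\tau(x)$, so that $t\to0$ and $t/\delta\to\infty$. In coordinates with $\mathbf n_\xi=e_1$, define
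\[
f_N(y)=(v+\alpha\log D_\delta)(\xi+ty)+\log m(\xi),\qquad l_N(y)=\log\big(D_\delta(\xi+ty)/t\big).
\]
The $f_N$ are uniformly bounded, and $f_N\to0$ on $\{y_1<0\}$ by \eqref{interior}. Outside $\Sigma$ we have $|L(v+\alpha\log D_\delta)|\le C\omega_\delta$, by \eqref{weights} and Lemma~\ref{Lem_barrier}. So the $f_N$ are locally equicontinuous on $\{y_1>0\}$, by \eqref{Holder}. Let $f$ be a limit point, defined to be zero on $\{y_1\le0\}$.

We have $l_N\to\log|y_1|$ pointwise off the hyperplane. The convergence also holds in $L^1((1+|y|)^{-d-2\sigma}dy)$, because $l_N\le C\log(2+|y|)$ and \eqref{volume} makes the negative parts uniformly integrable. On compact subsets of $\{y_1>0\}$,
\[
L(f_N-\alpha l_N)(y)=t^{2\sigma}\theta\mu_\theta(\xi+ty)=O\big((t/\delta)^\lambda e^{-c(t/\delta)^\lambda}\big)\longrightarrow0 .
\]
Therefore $L(f-\alpha\log|y_1|)=0$ on $\{y_1>0\}$. The one-dimensional Fourier transform gives, for $y_1>0$,
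\[
(-\Delta)^\sigma\log|y_1|=-\Gamma(2\sigma)\cos(\pi\sigma)\,y_1^{-2\sigma},\qquad(-\Delta)^\sigma\one_{\{y_1>0\}}=\frac{\Gamma(2\sigma)\sin(\pi\sigma)}{\pi}\,y_1^{-2\sigma}.
\]
It follows that $f+\alpha\pi\cot(\pi\sigma)\one_{\{y_1>0\}}$ is annihilated by $L$ on $\{y_1>0\}$. This function is bounded and vanishes on $\{y_1\le0\}$. By Lemma~\ref{Lem_Liouville}, applied to it and to its negative, it vanishes identically.

Thus $e^{-f_N(e_1)}\to\mathsf a$, which is \eqref{outer}. The sequence $x$ was arbitrary. Hence the relative error in \eqref{outer} is uniformly small once $N$ and $|\tau|/\delta$ are large and $|\tau|$ is small. Combining this with (i) gives the asymptotics of $F$.

\emph{Part \textup{(iii)}.} Here $\sigma=\alpha=\frac12$, $\lambda=\frac32$ and $\mathsf k=\frac23$. Put $b=2^{-2/3}$. The zeros of $\Ai$ are negative, so
\[
\mathcal G(z)=2\log\Ai(e^{-2\pi i/3}bz)-\tfrac23z^{3/2}
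\]
is holomorphic in the upper half-plane. By the asymptotics of $\Ai$ \cite[(9.7.5)]{NIST}, $\operatorname{Re}\mathcal G(z)+\frac12\log(1+|z|)$ is bounded there. For real $t$ we have \cite[(9.2.7), (9.2.11)]{NIST}
\[
\Ai(e^{-2\pi i/3}t)=\tfrac12e^{-\pi i/3}\big(\Ai(t)+i\Bi(t)\big),\qquad\Ai\Bi'-\Ai'\Bi=\frac1\pi .
\]
Let $F$ be given by \eqref{Airy}, and set $v_*=-\log F-\frac23t_+^{3/2}$. Then $v_*$ equals $\operatorname{Re}\mathcal G$ plus a constant on $\R$, so it has the growth required in \eqref{profile}. The operator $(-\partial_t^2)^{1/2}$ is the Dirichlet-to-Neumann map of the half-plane. By the Cauchy--Riemann equations,
\[
(-\partial_t^2)^{1/2}v_*=\partial_t\operatorname{Im}\mathcal G(t)=\frac{2b}{\pi\big(\Ai(bt)^2+\Bi(bt)^2\big)}-t_-^{1/2}=F-t_-^{1/2}.
\]
Uniqueness completes the proof. \qed

\subsection{Proofs of Theorem~\ref{Thm_Poisson} and Corollary~\ref{Cor_Gumbel}}

\begin{lem}\label{Lem_Poisson}
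Let $A_N\subset\R^d\setminus\Sigma$ be Borel sets with $N\mu_\theta(A_N)\to\Lambda<\infty$. Then the number of particles in $A_N$ converges to a Poisson variable with mean $\Lambda$, and its mean converges to $\Lambda$.
\end{lem}

\begin{proof}
By Theorem~\ref{Thm_corr} and \eqref{tail}, the expected number of particles outside $\cK$ tends to zero. So we may assume that $A_N\subset\cK$. Let $\nu_N=N\mu_\theta\one_{A_N}$. By \eqref{mu bounds}, $\|\nu_N\|_\infty=o(N)$, and hence $\eps\|g*\nu_N\|_\infty\to0$ by \eqref{interp}.

By Theorem~\ref{Thm_corr}, the $k$th factorial moment of the number of particles in $A_N$ equals
\[
(1+o(1))\int\prod_{i<j}e^{-\eps g(z_i-z_j)}\prod_j\nu_N(z_j)\,dz_j .
\]
The first product lies between $1-\eps\sum_{i<j}g(z_i-z_j)$ and $1$. The moment therefore tends to $\Lambda^k$, and the method of moments applies.
\end{proof}

For $1\le j\le d$, the quantity $N\theta^{-(\alpha+j)/\lambda}$ is a positive power of $N$, because
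\begin{equation}\label{positive power}
1-\frac{2\sigma(\alpha+j)}{d\lambda}=\frac{s\alpha+2\sigma(d-j)}{d\lambda}>0 .
\end{equation}
In particular, $b_N$ and $B_N$ are of order $\log N$.

\begin{proof}[Proof of Theorem~\ref{Thm_Poisson}]
Let $E\subset\partial\Sigma$ be a Borel set, let $y\in\R$, and put
\[
A_N=\{x\notin\Sigma:\ \bar x\in E,\ \theta\zeta(x)>b_N+y\}.
\]
By \eqref{tail}, only $A_N\cap\cK$ contributes to $N\mu_\theta(A_N)$. On this set, Lemma~\ref{Lem_zeta} gives $\tau/\delta\to\infty$ and $\theta\zeta=\theta\kappa(\bar x)\tau^\lambda+o(1)$ uniformly. Also $dx=(1+o(1))\,dS(\bar x)\,d\tau$. Using \eqref{outer} and substituting $u=\theta\kappa\tau^\lambda$, we find
\[
N\mu_\theta(A_N)=(1+o(1))\,\frac{\mathsf a}\lambda\int_Em\,\kappa^{-\gamma}\,dS\cdot N\theta^{-\gamma}\int_{b_N+y}^\infty u^{\gamma-1}e^{-u}\,du+o(1).
\]
By the choice of $b_N$, this converges to the measure of $E\times(y,\infty]$ under \eqref{intensity}. By additivity, the same holds for finite unions of rectangles $E\times(y,y']$.

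Lemma~\ref{Lem_Poisson} now gives convergence of the means and the void probabilities on all such unions. By Kallenberg's criterion \cite[Theorem 4.18]{Ka17}, this implies convergence to the simple point process with these means and void probabilities, namely the Poisson process \eqref{intensity}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor_Gumbel}]
Define $t$ by $\theta\kappa t^\lambda=B_N+y$. The event $M_N\le1+t$ says that there is no particle in $A_N=\{|x|>1+t\}$ in the first case, or in $A_N=\{x\cdot e_1>1+t\}$ in the second. In both cases, for $t<u\le\delta\log N$, the sphere of radius $1+u$ meets $A_N$ in a set of area $(1+o(1))\,\Omega\,(u-t)^{j-1}/\Gamma(j)$. By \eqref{outer}, \eqref{tail} and Laplace's method,
\begin{align*}
N\mu_\theta(A_N)&\sim\frac{\mathsf a\,m\,\Omega N}{\Gamma(j)}\int_t^\infty u^\alpha(u-t)^{j-1}e^{-\theta\kappa u^\lambda}\,du\\
&\sim\mathsf a\,m\,\Omega N\,t^\alpha\Big(\frac t{\lambda B_N}\Big)^je^{-B_N-y}\sim\Lambda_NB_N^{\gamma_j-j}e^{-B_N-y}\longrightarrow e^{-y}.
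\end{align*}
Lemma~\ref{Lem_Poisson} completes the proof.
\end{proof}

\end{document}
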